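# Strichartz estimates with arbitrarily small loss on Cartan–Hadamard manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every complete simply connected manifold with nonpositive sectional curvature and bounded geometry, the Schrödinger equation satisfies all the Euclidean Strichartz estimates on unit time intervals, endpoint included, with an arbitrarily small loss of derivatives. No symmetry and no model at infinity are assumed. The best estimate previously available in this class loses $1/p$ derivatives, up to a logarithm. We also show that the small loss cannot be removed, and that bounds on finitely many derivatives of the curvature are not enough.

## 1. Introduction

Let $(X,g)$ be a complete Riemannian manifold of dimension $n\ge2$. We are interested in the inequalities
$$\|e^{it\Delta}u_0\|_{L^p([0,1],L^q(X))}\le C\|u_0\|_{H^s(X)},\tag{1.1}$$
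where the couple $(p,q)$ is admissible:
$$\frac2p+\frac nq=\frac n2,\qquad p\ge2,\qquad q<\infty .$$
On $\mathbb R^n$ they hold with $s=0$ (see [KT]). On a general manifold of bounded geometry, the method of Burq, Gérard and Tzvetkov [BGT] gives $s=1/p$.

The value $s=0$ has mainly been reached in two situations. In the first, the metric is close to an explicit model at infinity and the trapped set is empty or small ([ST], [HTW], [Bo], [BGH]). In the second, a large group of isometries provides a formula for the propagator. This covers hyperbolic spaces ([AP], [IS]), Damek–Ricci spaces [APV] and noncompact symmetric spaces [AMPVZ].

Banica and Duyckaerts [BD] showed that, for radial solutions on rotationally symmetric manifolds, conditions on the curvature can replace the algebraic structure. They suggested that the sign of the curvature is the real cause of dispersion, and left the nonradial problem open. Under curvature assumptions alone, the best published result known to us is due to Huang, Sogge, Tao and Zhang [HSTZ] (see also [HS], [HQ]). In nonpositive curvature and bounded geometry, they prove that there is no loss at frequency $\lambda$ on intervals of length $\lambda^{-1}\log\lambda$. This is the Ehrenfest time, and it leaves a factor $(\lambda/\log\lambda)^{1/p}$ in (1.1).

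We remove this power of $\lambda$ in the simply connected case. Recall that $X$ is a **Cartan–Hadamard manifold** if it is complete and simply connected, with nonpositive sectional curvature. It then has **bounded geometry** if the curvature tensor $R$ and each of its covariant derivatives are bounded.

**Theorem 1.** *Let $X$ be a Cartan–Hadamard manifold of bounded geometry. Then (1.1) holds for every admissible couple and every $s>0$.*

This applies in particular to the universal cover of any closed manifold of nonpositive curvature. Although no geodesic of $X$ is trapped, the statement is optimal. Let $\mathcal C_X(\lambda)$ be the supremum of the left side of (1.1) over $\|u_0\|_2\le1$, $\|\nabla u_0\|_2\le\lambda$.

**Theorem 2.** *Let $n\ge2$ and let $(p,q)$ be admissible with $q>2$.*

*i) If $\omega(\lambda)\ge1$ is $O(\lambda^s)$ for all $s>0$, there is a Cartan–Hadamard manifold of bounded geometry with $\limsup \mathcal C_X(\lambda)/\omega(\lambda)=\infty$.*

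*ii) For every $k$ there is a smooth Cartan–Hadamard manifold, with $R,\dots,\nabla^kR$ bounded, on which (1.1) fails for some $s>0$.*

Theorem 1 has the following consequences.

**Corollary 1.1.** *Let $X$ be as in Theorem 1.*

*i) For each integer $k\ge1$, the equation $i\partial_tu+\Delta u=\pm|u|^{2k}u$ is locally well posed in $H^s(X)$ in the whole subcritical range $s>\frac n2-\frac1k$.*

*ii) If $n\ge3$, $s>0$ and $\lambda^{-1}\le\mu\le1$, then*
$$\|\mathbf 1_{[\lambda,\lambda+\mu]}(\sqrt{-\Delta})\|_{L^2\to L^{2n/(n-2)}}\le C_s\lambda^s(\lambda\mu)^{1/2}.$$

The spectral windows treated in [HSTZ] for general nonpositive curvature have width $1/\log\lambda$.

**Remark 1.2.** The time interval in Theorem 1 must be bounded. A Cartan–Hadamard manifold which contains a large flat ball, and has curvature $-1$ near infinity, has an $L^2$ eigenfunction.

Here is the idea of the proof. We add to the equation a damping term given by the Ricci tensor, averaged at the scale of a wave packet. The waves that survive it travel through almost flat regions, and they disperse. We switch this damping on with probability $\zeta$ in each short time interval. For $\zeta>0$ the Strichartz estimate follows from dissipation, and the main work is to extrapolate to $\zeta=0$. This is possible because a wave that meets much curvature is spread out. We quantify this by a complex deformation around each geodesic, which is dissipative because the distance is convex.

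Several tools are classical: complex scaling [AC], exponential weights [Da], wave packets for coefficients whose second derivatives are integrable in time [Ta], the doubling property of convex polynomials [BNW], and unitary dilations [SF]. The principle that instability produces decay is central in [NZ] and [BGH], where the flow is uniformly hyperbolic. The examples of Theorem 2 are related to the degenerate trapping studied in [Ch].

We do not treat here the case $s=0$ under strictly negative curvature, nor compact quotients.

In §2 we deduce Theorem 1 from three propositions. The geometric estimates are collected in §3, and the propositions are proved in §4, §5 and §6. Theorem 2 is proved in §7.

## 2. Reduction to a damped equation

### 2.1. General approach

Fix an admissible couple with $q>2$ and a small $\varepsilon>0$. Put $N=n+(n+2)/\varepsilon$ and fix an integer $\ell\ge1/\varepsilon$. We then choose, in this order, a large even integer $m$, a small $\eta>0$ and a small $\delta>0$. For large $\lambda$ we set
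$$M=\lfloor\lambda^\eta\rfloor,\qquad w=\lambda^\delta,\qquad \nu=\lambda^{-8n}.$$
Implicit constants may depend on $X,p,\varepsilon,m,\eta,\delta$. The exponents $C$ in expressions $M^C$ never depend on $\eta$ or $\delta$.

Let $\beta=b(\lambda^{-1}\sqrt{-\Delta})$, where $b$ is a real even Schwartz function, positive on $[-2,2]$, with $\operatorname{supp}\hat b\subset[-1,1]$. The kernel of $\beta$ is $O(\lambda^n)$ and is supported within distance $1/\lambda$ of the diagonal [CGT]. Define
$$S(T)=1+\|\beta e^{it\Delta}\|_{L^2\to L^p([0,T],L^q)} .$$
By dyadic summation, it is enough to prove $S(1)\lesssim\lambda^{4\varepsilon}$.

Let $\lambda^{-2}\le\tau\le\lambda^{-\varepsilon}$ and $h=\sqrt\tau$. Since $\eta$ is small, each power $M^C$ below is less than $h^{-1/8}$. Denote by $P_y$ the parallel transport from $z$ to $\exp_zy$, and define
$$\mathcal D_z(\xi,\xi)=-(wh)^2\operatorname*{avg}_{y\in T_zX,\ |y|\le wh}\operatorname{Ric}(P_y\xi,P_y\xi)\ \ge0 .$$
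Let $D$ be the operator associated with the form $\int\mathcal D(\nabla u,\nabla\bar u)$. We shall use the contractions
$$V_\alpha(t)=e^{t((i+\nu)\Delta-\alpha D)}\quad(0\le\alpha\le1),\qquad U=V_0,$$
$$F_s=U(s)V_1(\tau-2s)U(s),\qquad F=\operatorname*{avg}_{\tau/8\le s\le\tau/4}F_s,$$
and the family
$$G(\zeta)=(1-\zeta)U(\tau)+\zeta F .$$
A **word** of duration $T$ is a finite product of operators $V_0(t)$ and $V_1(t)$ whose times add up to $T$. For $0\le\zeta\le1$, $G(\zeta)^l$ is an average of words.

Fix $\chi\in C_0^\infty((-2,2),[0,1])$ equal to $1$ on $[-1,1]$. Given a geodesic $\gamma$ of speed at most $\lambda^{6n}$, put $\chi_t=\chi\big(d(\cdot,\gamma(t))/(M^2h)\big)$.

**Proposition 2.1.** *If $\tau/2\le\tau_1\le\tau$, then*
$$\|\beta U(t)V_1(\tau_1)^*\|_{L^2\to L^p([0,\tau_1],L^q)}\lesssim w^{n/2}.$$

**Proposition 2.2.** *Let $\mathcal V$ be a word of duration $T\in[\tau/2,2M\tau]$. Inserting $\chi_t$ in $\mathcal V$ at a bounded number of times $t$ changes $\mathbf 1_{B(\gamma(T),h)}\mathcal V\,\mathbf 1_{B(\gamma(0),h)}$ by $O(\lambda^{-N})$ in operator norm.*

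**Proposition 2.3.** *If $l\le M$ and $0\le\zeta\le M^{-2\varepsilon}$, then*
$$\|\chi_{l\tau}\,\partial_\zeta^\ell\big(G(\zeta)^l\big)\chi_0\|\lesssim M^{\varepsilon\ell}.$$

### 2.2. Induction on the length of the time interval

**Lemma 2.4.** $S(M\tau)^2\lesssim M^{3\varepsilon}S(\tau)^2+M^3$.

*Proof. Step 1: duality.* Let $I=[\tau/4,3\tau/4]$. Two translates of $\bigcup_{j=0}^M(j\tau+I)$ cover $[0,M\tau]$. So we must bound $\|\int e^{-it\Delta}\beta f(t)\,dt\|_2^2$ for $f$ supported in this union, with norm $1$ in $L^{p'}L^{q'}$.

The part of $f$ where $|f(t,z)|\le\|f(t)\|_{q'}$ is bounded in $L^1L^2$, and we discard it. What remains satisfies $\|f\|_{L^1L^1}\lesssim1$.

Put $f_j=f(j\tau+\cdot)|_I$, so that $\sum\|f_j\|_{L^{p'}L^{q'}}^2\le1$. Let
$$\mathcal Ou=(\beta U(t)u)_{t\in I},\qquad \mathcal O'f_j=\int_IU(\tau-t)\beta f_j(t)\,dt,$$
$$\Psi(\zeta)=\sum_{i<j}\big\langle \mathcal O\,G(\zeta)^{j-i-1}\mathcal O'f_i,f_j\big\rangle .$$
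Expand the square. In the off-diagonal terms, replacing $e^{it\Delta}$ by $U(t)$ costs $O(\nu\lambda^{n+2})$. The quantity to be bounded is therefore $\lesssim S(\tau)^2+|\Psi(0)|$.

*Step 2: positive $\zeta$.* For $s\in[\tau/8,\tau/4]$ and $V=V_1(\tau-2s)$, write
$$U(t)=U(t-s)(1-V^*V)U(s)+U(t-s)V^*VU(s).$$
Averaging in $s$ gives $\mathcal O=\mathcal O_1+\mathcal O_2$. Proposition 2.1 yields $\|\mathcal O_2\|\lesssim w^{n/2}$. Moreover $\|(1-V^*V)U(s)u\|^2\le\|u\|^2-\|F_su\|^2$. By convexity of the squared norm, with $G=G(\zeta)$ and $0<\zeta\le1$,
$$\|\mathcal O_1u\|^2\lesssim S(\tau)^2(\|u\|^2-\|Fu\|^2)\le\zeta^{-1}S(\tau)^2\|(1-G^*G)^{1/2}u\|^2 .$$
The operator $G$ is its own transpose, and $\mathcal O'$ is the transpose of $\mathcal O$ up to a reflection of $I$. Hence $\mathcal O'$ has the transposed decomposition, with $(1-GG^*)^{1/2}$ as a left factor of its first part.

The matrix
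$$\big((1-G^*G)^{1/2}G^{j-i-1}(1-GG^*)^{1/2}\big)_{i<j}$$
has norm at most $2$ on $\ell^2L^2$. Indeed, starting from $x_0=0$, set
$$x_{j+1}=Gx_j+(1-GG^*)^{1/2}a_j,\qquad b_j=(1-G^*G)^{1/2}x_j-G^*a_j .$$
The map $(x_j,a_j)\mapsto(x_{j+1},b_j)$ is unitary, so $\sum\|b_j\|^2\le\sum\|a_j\|^2$.

We bound the terms containing $\mathcal O_2$ or its transpose by summing over $j-i$. This gives
$$|\Psi(\zeta)|\lesssim\zeta^{-1}S(\tau)^2+M^2w^n .\tag{2.1}$$

*Step 3: derivatives.* Choose $k\equiv1\pmod{\ell+1}$, independent of $\lambda$, with $\lambda^{n+1}\le M^{\varepsilon k}\le\lambda^{n+2}$. We claim that
$$|\Psi^{(k)}(\zeta)|\lesssim M^{3\varepsilon k},\qquad 0\le\zeta\le M^{-2\varepsilon}.\tag{2.2}$$
Since $f$ is bounded in $L^1L^1$, the left side is at most $C\lambda^n$ times the supremum of
$$\|\mathbf 1_{B(z,h)}U(t)\,\partial_\zeta^k(G^l)\,U(t')\mathbf 1_{B(z',h)}\|$$
over $z,z'\in X$, $t,t'\in I$ and $l<M$.

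Let $\gamma$ join $z'$ to $z$ in time $T=t+l\tau+t'$. The energy estimate with an exponential weight bounds a word, between sets at distance $d$, by $e^{-c\nu d^2/T}$. So we may assume that the speed of $\gamma$ is at most $\lambda^{6n}$.

The operator $\partial_\zeta^k(G^l)/k!$ is the sum of all products in which $k$ of the factors $G$ are replaced by $F-U(\tau)$. Among these $k$ factors, mark those of rank $1,\ell+2,2\ell+3,\dots,k$. By Proposition 2.2 we may insert $\chi_t$ on both sides of each marked factor, with total error $O(M^k\lambda^{-N})=O(\lambda^{-n})$.

Fix the marked positions and sum over the others. Between two consecutive marks we obtain the operator of Proposition 2.3, divided by $\ell!$. The product is therefore $O(M^{\varepsilon k})$. There are at most $M^{\varepsilon k+1}$ choices of marked positions, and (2.2) follows.

*Step 4: extrapolation.* By (2.2), the $k$-th finite difference of $\Psi$ at $0$, with step $M^{-3\varepsilon}$, is $O(1)$. Thus
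$$|\Psi(0)|\lesssim1+\max_{1\le j\le k}|\Psi(jM^{-3\varepsilon})|,$$
and (2.1) concludes the proof. ∎

*Proof of Theorem 1.* The kernel bounds for $\beta$ give $S(\lambda^{-2})\lesssim1$. A bounded number of applications of Lemma 2.4 gives $S(\lambda^{-\varepsilon})^2\lesssim\lambda^{7\varepsilon}$. Summing over $O(\lambda^\varepsilon)$ intervals, we get $S(1)\lesssim\lambda^{4\varepsilon}$. ∎

*Proof of Corollary 1.1.* For i), take $p$ slightly larger than $2k$. Theorem 1 and the Sobolev embedding show that $e^{it\Delta}$ maps $H^s$ to $L^pL^\infty$. In bounded geometry, $\|uv\|_{H^s}\lesssim\|u\|_\infty\|v\|_{H^s}+\|v\|_\infty\|u\|_{H^s}$. The usual contraction argument in $C_tH^s\cap L^pL^\infty$ applies, as in [BGT].

For ii), integrate $e^{it(\Delta+\lambda^2)}$ against a positive bump of mass one and width $c(\lambda\mu)^{-1}$. The resulting multiplier is bounded below on the window. Apply the Cauchy–Schwarz inequality in time and Theorem 1 with $p=2$. ∎

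## 3. Geometric estimates

From now on, geodesics $\gamma(t)$ have speed $O(\lambda^{6n})$. A quantity is **negligible** if it is $O(\lambda^{-N'})$, where $N'$ can be made as large as we wish by increasing $m$.

If all derivatives of a function $b$ are $O(A)$ on the unit ball, comparison with its Taylor polynomial gives
$$\sup_{B(\varrho r)}|\partial^jb|\lesssim\varrho^mr^{-j}\Big(\operatorname*{avg}_{B(r)}|b|+Ar^m\Big),\qquad1\le\varrho\le1/r.\tag{3.1}$$
We use this with $r\le\lambda^{-\varepsilon/4}$, in situations where the last term is negligible.

### 3.1. The distance function

The Hessian of the distance is nonnegative, and bounded away from the pole. We need its next two derivatives, with an almost linear bound on the last one.

**Lemma 3.1.** *Let $\rho$ be the distance to a point. For $\rho\ge1$,*
$$|\nabla^3\rho|^2\lesssim\log(2+\rho),\qquad|\nabla^4\rho|\lesssim\rho\log(2+\rho).$$

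*Proof.* Let $e=\nabla\rho$, $H=\nabla^2\rho$ and $K=-R(\cdot,e)e\ge0$, so that $\nabla_eH+H^2=K$. Along a radial geodesic, let $J'=HJ$ with $|J(\rho)|=1$. Then $|J|\le1$ on $[1,\rho]$ and
$$(|J|^2)''=2|J'|^2+2\langle KJ,J\rangle .$$
Define a vector $E$ by $\langle E,a\rangle=(\nabla_aH)(J,J)$. Differentiating the Riccati equation in the direction $a$ gives
$$\langle E'+HE,a\rangle=-\langle(\nabla_aR)(J,e)e,J\rangle-2\langle R(J,Ha)e,J\rangle+2\langle R(a,e)J,J'\rangle .$$

Take $|a|=1$. The first term is the derivative of a nonnegative function with bounded second derivative, obtained by transporting $J$ and $e$ along the geodesic of direction $a$. It is therefore $O(\langle KJ,J\rangle^{1/2})$. So is the second term, by the Cauchy–Schwarz inequality for the semidefinite form $\langle R(J,\cdot)\cdot,J\rangle$. The third is $O(|J'|)$.

As $H\ge0$, we get $|E|'\lesssim((|J|^2)'')^{1/2}$. Integration by parts shows that
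$$\int_1^\rho(|J|^2)''(r)\,(1+\rho-r)\,dr\lesssim1 .$$
The Cauchy–Schwarz inequality now gives the first bound.

Differentiate the Riccati equation once more and evaluate on four such fields. The terms in which $H$ acts on $\nabla^4\rho$ are accounted for by $J_i'=HJ_i$, and we find
$$\big|\big(\nabla^4\rho(J_1,J_2,J_3,J_4)\big)'\big|\lesssim1+|\nabla^3\rho|^2 .$$
Integration gives the second bound. ∎

### 3.2. Coordinates moving along a geodesic

Choose a parallel frame along $\gamma$ and write $z=\exp_{\gamma(t)}x$. Let $g(t,x)$ be the matrix of the metric and $\Theta=\sqrt{\det g}$. Let $Y=\partial_tz$, and let $\Xi$ be the parallel extension of $\gamma'(t)$ along the rays. Put
$$a_j=\tfrac12(\langle Y,\partial_j\rangle-\gamma'_j),\qquad W=\tfrac14(|Y|^2-|\gamma'|^2),\qquad\Phi=\tfrac12\gamma'\cdot x+\tfrac14|\gamma'|^2t .$$
Along the ray $s\mapsto sx$, write the Jacobi equation as $Z''=KZ$, with $0\le K\lesssim|x|^2$. If $Z(0)=v\gamma'$ and $Z'(0)=y$, then $Z(1)=vY+y^j\partial_j$. Taylor's formula for $|Z|^2$ gives
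$$\tfrac14g(y,y)+v\,a\cdot y+Wv^2=\tfrac12\int_0^1(1-s)\big(|Z'|^2+\langle KZ,Z\rangle\big)\,ds\ \ge0 .\tag{3.2}$$
In particular $|a|^2\lesssim W$ for $|x|\le1$. Also, $W$ vanishes to second order at $0$ and is nondecreasing along rays.

Define the nonnegative matrix $\mathsf k_{jk}=-\langle R(\partial_j,Y)Y,\partial_k\rangle$ and the number
$$\kappa_r(t)=1+\sup_{|x|\le r}|\operatorname{Ric}(\Xi,\Xi)| .$$
We write $O_r(A)$ for a function whose $x$-derivatives of order $j$ are $O(Ar^{-j})$ on $|x|\le r$.

**Lemma 3.2.** *Let $h\le r\le\lambda^{-\varepsilon/4}$ and $\kappa=\kappa_r(t)$. Then*
$$g-I=O_r(r^2),\quad \nabla\Xi,\nabla Y,\partial_tg=O_r(r\sqrt\kappa),\quad Y-\Xi,\,a=O_r(r^2\sqrt\kappa),\quad W=O_r(r^2\kappa),$$
$$\mathsf k=2\partial_x^2W+\partial_t\,O_r(r\sqrt\kappa)+O_r(r^2\kappa),\qquad\operatorname{tr}\mathsf k=|\operatorname{Ric}(\Xi,\Xi)|+O_r(r^2\kappa).\tag{3.3}$$

*Proof.* For unit vectors $b,b'$, semidefiniteness gives
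$$|\langle R(\xi,b)b,b'\rangle|\lesssim|\operatorname{Ric}(\xi,\xi)|^{1/2}.$$
By polarization, $\langle R(\xi,\cdot)\cdot,\cdot\rangle$ is alternating up to an error of this size. Its alternating part vanishes by the Bianchi identity. Hence $|R(\cdot,\cdot)\Xi|\lesssim\sqrt\kappa$.

Along a ray we have
$$(\nabla_{s\partial_j}\Xi)'=R(x,s\partial_j)\Xi,\qquad(Y-\Xi)''=KY,\qquad\langle\Xi,s\partial_j\rangle''=\langle K\Xi,s\partial_j\rangle .$$
Together with $\partial_tg=2\operatorname{sym}\nabla Y$ and (3.2), these give the sup bounds in the first line. The derivative bounds follow from (3.1).

For a constant direction $e$, commuting covariant derivatives gives
$$\mathsf k_{ee}=\tfrac12\partial_t^2g_{ee}-|\nabla_eY|^2-\langle\nabla_eD_tY,\partial_e\rangle,\qquad\langle D_tY,\partial_j\rangle=2\partial_ta_j-2\partial_jW .$$
With $\Gamma^j=\Gamma^j_{ee}$ the Christoffel symbols, this reads
$$\mathsf k_{ee}=2\partial_e^2W+\partial_t\big(\tfrac12\partial_tg_{ee}-2\partial_ea_e+2\Gamma\cdot a\big)-2\partial_t\Gamma\cdot a-2\Gamma\cdot\partial W-|\nabla_eY|^2 .$$
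Since $\Gamma=O_r(r)$ and $\partial_t\Gamma=O_r(\sqrt\kappa)$, the first part of (3.3) follows. The second follows from the bounds on $g-I$ and $Y-\Xi$. ∎

Let $1\le\varrho\le M^6$. Let $\tilde\kappa$ be the analogue of $\kappa$ for a vector $\xi$ based within distance $\varrho wh$ of $\gamma(t)$. By (3.1) and the bound on $\nabla\Xi$,
$$\tilde\kappa_{wh}\lesssim\varrho^m\kappa_{wh}+|\xi-\Xi|^2,\qquad(wh)^2\kappa_{wh}\approx\mathcal D(\gamma',\gamma')+(wh)^2 .\tag{3.4}$$
Thus $\mathcal D(\xi,\xi)+1$ changes by a bounded factor under parallel transport over a distance $wh$. Applying (3.1) along a geodesic of unit direction $e$, we obtain
$$|\nabla_e^j\mathcal D(\xi,\xi)|\lesssim(wh)^{-j}\big(\mathcal D(\xi,\xi)+1\big),\qquad|\xi|\lesssim\lambda^{6n}.\tag{3.5}$$
By homogeneity, the same holds for all $\xi$ with $\nu|\xi|^2$ in place of $1$.

### 3.3. The equation in these coordinates

The substitution $u=\Theta^{-1/2}e^{i\Phi}v$ turns the free equation into
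$$i\partial_tv=(i\partial+a)\cdot g^{-1}(i\partial+a)v-Wv+Q_0v,$$
where $Q_0$ is bounded with all its $x$-derivatives on $|x|\le1$. The main contribution of $\alpha D-\nu\Delta$ is the potential $\frac\alpha4\mathcal D(\Xi,\Xi)+\frac\nu4|\gamma'|^2$. By Lemma 3.2, for $r\ge wh$ the terms other than this potential, $W$ and the flat Laplacian have the form
$$O_r(r^2)\partial^2+O_r(r+r^2\sqrt\kappa)\partial+O_r(1+r\sqrt\kappa+r^4\kappa).$$

Now let $\lambda^{-2}/2\le\tau_1\le\tau$. Take $\tau_1$ as the unit of time and $\sqrt{\tau_1}$ as the unit of length. Rename $\tau_1W$ and $\tau_1^2\mathsf k$ as $W$ and $\mathsf k$, and put
$$\hat\kappa=\tau\tau_1\kappa_{wh},\qquad d=\tfrac{\tau_1}4\mathcal D(\Xi,\Xi),\qquad d_*=\tfrac{\tau_1}4\nu|\gamma'|^2 .$$
On $|x|\le M^6$, the equation defining $V_\alpha$ becomes
$$\partial_tv=i\Delta_xv+(iW-\alpha d-d_*)v+\sum_{j=0}^2E_j\partial_x^jv,\qquad E_j=O\big(h^{3/4}(1+\hat\kappa)^{1-j/2}\big).\tag{3.6}$$
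When $\tau_1=\tau$, we also have
$$\mathsf k=2\partial_x^2W+\partial_tO(h^{3/4}\sqrt{\hat\kappa})+O(h^{3/4}\hat\kappa),\qquad d=\frac{w^2}4\operatorname*{avg}_{B(x,w)}\operatorname{tr}\mathsf k+O(h^{3/4}\hat\kappa).\tag{3.7}$$
All these error bounds hold for the $x$-derivatives as well.

## 4. Wave packets for the damped equation

In this section we prove Proposition 2.1.

*Step 1: decomposition.* Let $\lambda^{-2}/2\le\tau_1\le\tau$, and fix a nonzero real radial function $A\in C_0^\infty(B(1))$. Parametrize geodesics by $\gamma(0)=y$, $\gamma'(0)=2\xi$, with measure $d\gamma=(2\pi)^{-n}dy\,d\xi$. For $z=\exp_yx$, put
$$\phi_\gamma(z)=(\mu(z)\Theta)^{-1/2}e^{i\xi\cdot x}\tau_1^{-n/4}A(x/\sqrt{\tau_1}),\qquad\mu(z)=\tau_1^{-n/2}\int A\big(\exp_y^{-1}z/\sqrt{\tau_1}\big)^2dy .$$
The function $\mu$ is comparable to $1$ and is uniformly smooth at scale $\sqrt{\tau_1}$. Plancherel's theorem gives $\int\phi_\gamma\langle\cdot,\phi_\gamma\rangle\,d\gamma=1$.

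The part of this integral where $|\xi|>\lambda^{6n}$ has norm $O(\lambda^{-n})$ after composition on the left with $V_\alpha(\tau_1)$. Indeed, this part maps $u$ to a function of norm $\lesssim\lambda^{-6n}(\|\nabla u\|+\lambda\|u\|)$. Moreover $V_\alpha$ is an analytic contraction semigroup in a sector of angle $c\nu$, so $\|\nabla V_\alpha(\tau_1)^*\|\lesssim(\nu\tau_1)^{-1/2}$. From now on $|\xi|\le\lambda^{6n}$.

*Step 2: propagation.* Use the rescaled variables of §3.3, and let $N_\gamma(t)=\int_0^td(s,0)\,ds$. Consider times $t\le1$ such that
$$N_\gamma(t)\le2w^{3/2},\qquad\alpha N_\gamma(t)\le2w^{1/2}.$$
By (3.4), $\int_0^t(1+\alpha w)\hat\kappa\lesssim w^{-1/2}$. On $|x|\le w$, with all derivatives,
$$W=O(\hat\kappa\langle x\rangle^2),\qquad d(t,x)-d(t,0)=O(w\hat\kappa\langle x\rangle).$$
Factor out $e^{-\alpha N_\gamma(t)-d_*t}$ in (3.6), and cut off the remaining perturbation at $|x|\approx w$. We obtain the free equation, perturbed by an operator on the Schwartz space whose bounds have time integral $O(w^{-1/2})$.

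Take a Born series of large fixed order, and cut it off inside $|x|\le w$. This gives an approximate solution $v_\gamma^\alpha$ with initial value $\phi_\gamma$, whose error is smaller than any prescribed power of $\lambda^{-1}$. It is a polynomial in $\alpha$ whose coefficients are bounded in the Schwartz space.

For $1/w\le\alpha\le1$, put
$$u_\gamma^\alpha(t)=\chi\big(\alpha N_\gamma(t)/\sqrt w\big)\,e^{-\alpha N_\gamma(t)-d_*t}\,v_\gamma^\alpha(t).$$
This is an approximate solution on all of $[0,1]$, because the exponential is at most $e^{-\sqrt w}$ where $\chi$ varies. Call $\gamma$ **flat** if $N_\gamma(1)\le2\sqrt w$. For flat $\gamma$ the same formula works for all $\alpha\in[0,1]$, and the cutoff equals $1$ when $\alpha\le1/2$. For the other geodesics, $u^1_\gamma(1)=0$.

Return to the original variables. At time $t$ the errors are supported in $B(\gamma(t),1)$. By Liouville's theorem, the geodesics for which this ball contains a given point have measure $O(\lambda^{6n^2})$. Schur's test and Duhamel's formula therefore allow us to replace $V_\alpha(t)\phi_\gamma$ by $u_\gamma^\alpha(t)$ in superpositions, with an error $O(\lambda^{-n})$ in operator norm.

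*Step 3: dispersion.* The kernel of $\int u^\alpha_\gamma(\tau_1)\langle\cdot,\phi_\gamma\rangle\,d\gamma$ at $(z,z')$ is at most $C\tau_1^{-n/2}$ times the measure of
$$\{\gamma:\ \gamma(0)\in B(z',\sqrt{\tau_1}),\ \gamma(\tau_1)\in B(z,w\sqrt{\tau_1})\}.$$
This measure is $O(w^n)$, since $\exp_y^{-1}$ is $1$-Lipschitz. Using the trivial bound $O(\lambda^n)$ for $t\le\lambda^{-2}$, we get
$$\|\beta V_\alpha(t)\beta\|_{L^1\to L^\infty}\lesssim w^nt^{-n/2},\qquad0<t\le\tau,\quad1/w\le\alpha\le1 .$$
Every contraction semigroup is the compression of a unitary group on a larger Hilbert space [SF]. Apply the Keel–Tao theorem [KT] to this group, followed by the projection onto $L^2$ and by $\beta$. It gives
$$\|\beta V_\alpha(t)\|_{L^2\to L^p([0,\tau],L^q)}\lesssim w^{n/2},\qquad1/w\le\alpha\le1 .\tag{4.1}$$

*Step 4: conclusion.* Let $\Pi=\int_{\rm flat}\phi_\gamma\langle\cdot,\phi_\gamma\rangle\,d\gamma$. By Steps 1 and 2,
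$$V_1(\tau_1)^*=\Pi V_1(\tau_1)^*+O(\lambda^{-n}).$$
For flat $\gamma$ and $\alpha\le1/2$, each $\alpha$-derivative of $u^\alpha_\gamma$ costs $O(\sqrt w)$. So its finite difference of order $J$ at $\alpha=0$, with step $1/w$, is $O(w^{-J/2})$. For large fixed $J$, Schur's test gives
$$U(t)\Pi=\sum_{j=1}^J(-1)^{j+1}\binom JjV_{j/w}(t)\Pi+O(\lambda^{-n}),\qquad0\le t\le\tau_1 .$$
Proposition 2.1 now follows from (4.1). ∎

## 5. Complex deformation around a geodesic

### 5.1. The deformed equation

Let $\mathcal V$ be a word of duration $T\in[\tau/2,2M\tau]$. It is the propagator of $(i+\nu)\Delta-\alpha(t)D$ for a step function $\alpha$ with values in $\{0,1\}$. Put
$$\rho=d(z,\gamma(t)),\qquad\varphi(t)=t(T-t)/T^2,\qquad c(t)=1+i\theta\varphi(t).$$
We assume, for a small constant $\theta_0$ depending only on $X$ and $m$, that
$$\theta\le\theta_0,\qquad\theta r_0\le\theta_0wh,\qquad\theta r_0^2\ge wT,\qquad r_0\le M^5h .\tag{5.1}$$
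Let $\mathbf 1_t$ be the indicator of a ball centered at $\gamma(t)$, of radius at most $(T/\theta)^{1/2}$.

In the equation of §3.3, make the formal substitution
$$v\longmapsto c^{n/2}e^{-ic\dot c|x|^2/4}\,v(t,cx),\tag{5.2}$$
the coefficients being evaluated at $cx$ by Taylor's formula. Let $\mathcal V^\theta$ be the propagator of the resulting equation on $|x|<r_0$, with Dirichlet conditions.

**Proposition 5.1.** *Assume (5.1).*

*i) If $\theta\le M^{-1}$, inserting $\chi(\rho/r_0)$ at a bounded number of times changes $\mathbf 1_T\mathcal V\mathbf 1_0$ by $O(\lambda^{-N})$.*

*ii) We have $\mathbf 1_T\mathcal V\mathbf 1_0=J_T\mathcal V^\theta J_0+O(\lambda^{-N})$, where $J_0,J_T$ are bounded and independent of the word. Solutions with data $J_0u$, $\|u\|\le1$, are $O(\lambda^{-N})$ in $L^2(|x|>r_0/2)$ at all times.*

*iii) For every Lipschitz function $\omega(x)$, solutions of the Dirichlet problem satisfy*
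$$\frac d{dt}\|\omega v\|^2+C^{-1}\theta\varphi\int_{|x|<r_0}\big(|\nabla(\omega v)|^2+W|\omega v|^2\big)\le\frac{C\|v\nabla\omega\|^2}{\theta\varphi+\lambda^{-12n}}+C\|\omega v\|^2 .\tag{5.3}$$

Proposition 2.2 is part i), with $\theta=M^{-2}$ and $r_0=M^2h$.

*Proof. Step 1: extension to all of $X$.* Let $f(r)=r^2/2$ for $r\le r_0$. Continue $f'$ so that it is nondecreasing on $[r_0,2r_0]$, is a constant at most $2r_0$ on $[2r_0,\lambda^{13n}]$, and decreases to $0$ at $2\lambda^{13n}$. We require $|f^{(j+1)}|\lesssim r_0r^{-j}$ for $r\ge r_0$. Set
$$\sigma=\theta\varphi(t)f'(\rho),\qquad\mathfrak r=\rho+i\sigma .$$
For a tensor written in a parallel frame along a radial geodesic, its value at $\mathfrak r$ will mean the value of its Taylor polynomial of degree $m$ at $\rho$. Products of complex vectors are bilinear.

Let $(v,\xi)$ be a tangent vector to $\mathbb R\times X$ at $(t,z)$. Along the radial geodesic, let $Z$ be the normal Jacobi field with $Z(0)=v\gamma'^\perp$ and $Z(\rho)=\xi^\perp$. By convexity of $|Z|$ and the Jacobi equation, its derivatives are $O((|\xi|+|v\gamma'|)/\min(\rho,1))$. Define $B=I+O(\theta)$ and $e$ by
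$$B\xi+ev=\big(\langle\xi,\partial_\rho\rangle+i\,d\sigma(v,\xi)\big)\partial_\rho+Z(\mathfrak r).$$
If $i\sigma$ were real, this would be the differential of the map that moves $z$ away from $\gamma(t)$ by the distance $i\sigma$.

Put $\psi=\frac12\log\det B$ and $\nabla_\theta u=(B^{\mathsf T})^{-1}(\nabla u-u\nabla\psi)$. The corresponding pullback of the equation, acting on half-densities, has the weak form
$$\int\tilde u\,\partial_tu-\tfrac12B^{-1}e\cdot(\tilde u\nabla u-u\nabla\tilde u)+\big((i+\nu)g+\alpha\mathcal D(\mathfrak r)\big)(\nabla_\theta u,\nabla_\theta\tilde u)=0 .\tag{5.4}$$
We take (5.4) as a definition. Conjugate it by writing
$$u=e^{i\Phi^*}v,\qquad\tilde u=e^{-i\Phi^*}\tilde v,\qquad\Phi^*=\Phi(\mathfrak r)+\tfrac12c\dot cf(\rho),$$
and call the result $\mathcal L_\theta v=0$. In $\rho<r_0$, this is the equation given by (5.2); different truncations of the Taylor series change its coefficients negligibly. Outside a compact set it is conjugate to the original equation.

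*Step 2: dissipation of the main part.* Omit $\psi$, $\nu$ and $\mathcal D$ for the moment. The equation then corresponds to the Lagrangian
$$\mathbf L(v,\xi)=\tfrac14(B\xi+ev)^2-v\,d\Phi^*(v,\xi)=A(\mathfrak r)+\tfrac14(d\mathfrak r)^2-\tfrac12v\,d(c\dot cf).$$
Here the differentials are evaluated on $(v,\xi)$, and
$$A(r)=\tfrac14\big(Z(r)^2-Z(0)^2\big)-\tfrac r2\,Z(0)\cdot Z'(0).$$
The derivative $A'(r)=\frac12\int_0^r(|Z'|^2+\langle KZ,Z\rangle)$ is nonnegative and nondecreasing. Apply (3.1) to $A'$ and to $Z'$ on the interval of length $\min(\rho,r_0)$ ending at $\rho$. Since $\sigma\le2\theta\min(\rho,r_0)$, we get, up to negligible forms,
$$\operatorname{Im}A(\mathfrak r)=(1+O(\theta))\,\sigma A'(\rho),\qquad|\operatorname{Im}Z(\mathfrak r)|^2\lesssim\sigma A'(\rho).$$
The imaginary part of the other two terms of $\mathbf L$ is exactly $\frac12\sigma_\rho(d\rho)^2+\theta T^{-2}fv^2$. Note that $\sigma_\rho\ge-\lambda^{-13n}$ and $\sigma_t^2\lesssim\theta T^{-2}f$. Put
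$$\mathcal E=\sigma A'(\rho)+|\sigma_\rho|\,|d\rho|^2+\theta T^{-2}f|v|^2 .$$
Up to errors $O(\lambda^{-13n}(|\xi|^2+\lambda^{12n}|v|^2))$, we have shown
$$\operatorname{Im}\mathbf L\approx\mathcal E,\qquad|(\operatorname{Im}B)\xi+(\operatorname{Im}e)v|^2+|\partial_\xi\operatorname{Im}\mathbf L|^2\lesssim\mathcal E .\tag{5.5}$$
The bound on $\partial_\xi\operatorname{Im}\mathbf L$ is the Cauchy–Schwarz inequality. We extend these real forms to complex $(v,\xi)$ as Hermitian forms.

Now let $v$ be a function, and define $\xi$ by $\partial_\xi\mathbf L(v,\xi)=-i\nabla v$. Write $\mathbf L=\frac14\mathbf g(\xi,\xi)+v\,\mathbf a\cdot\xi+\mathbf Wv^2$. With $\tilde v=\bar v$, the spatial integrand of the equation is $i\mathcal H$, where
$$\mathcal H=\mathbf g^{-1}(-i\nabla v-\mathbf av,\ i\nabla\bar v-\mathbf a\bar v)-\mathbf W|v|^2 .$$
Substitution gives $\mathcal H+\mathbf L((v,\xi),(\bar v,\bar\xi))=\operatorname{Re}(-i\nabla v\cdot\bar\xi)$. Hence $\operatorname{Re}(i\mathcal H)=(\operatorname{Im}\mathbf L)(v,\xi)$.

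*Step 3: the other terms.* After one integration by parts, $\psi$ adds to $\mathcal H$ the potential
$$Q=\operatorname{div}\big((B^{\mathsf T}B)^{-1}\nabla\psi\big)+(B^{\mathsf T}B)^{-1}(\nabla\psi,\nabla\psi).$$
The Taylor coefficients defining $B$ are polynomials in $\nabla\rho$, $\nabla^2\rho$ and derivatives of the curvature. Using Lemma 3.1 in the last case, we obtain
$$|Q|+|\nabla\psi|^2\lesssim\begin{cases}1,&\rho\le r_0,\\ \theta r_0^{-2},&r_0\le\rho\le1,\\ \theta r_0\,\rho\log\lambda,&1\le\rho\le2\lambda^{13n}.\end{cases}$$
In the last two regions $f\gtrsim r_0\rho$. Since $r_0^2\ge wT$ and $T\le\lambda^{-\varepsilon/2}$, the bound there is $o(\theta T^{-2}f)$. So these terms are absorbed by $\mathcal E$.

Put
$$\pi_\theta=-ie^{-i\Phi^*}\nabla_\theta u=\tfrac12(B\xi+ev)+i(B^{\mathsf T})^{-1}v\nabla\psi .$$
The remaining integrand is $(\nu g+\alpha\mathcal D(\mathfrak r))(\pi_\theta,\overline{\pi_{-\theta}})$. Changing $\theta$ to $-\theta$ conjugates the coefficients of $\mathbf L$, and thus changes $\xi$ by $O(|\partial_\xi\operatorname{Im}\mathbf L|)$. So (5.5) gives
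$$|\pi_\theta-\pi_{-\theta}|^2\lesssim\mathcal E+|v|^2,$$
with the same errors as before. By (3.5) and (5.1), the form $\mathcal D(\mathfrak r)-\mathcal D$ is $O(\theta_0)$ relative to $\mathcal D+\nu g$. The real part of the remaining integrand is therefore at least
$$\tfrac12(\nu g+\alpha\mathcal D)(\pi_\theta,\bar\pi_\theta)-C(wh)^2|\pi_\theta-\pi_{-\theta}|^2 .$$
Since $|\xi|\lesssim|\pi_\theta|+\lambda^{6n}|v|$, the errors in (5.5) are $o(\nu|\pi_\theta|^2+|v|^2)$. Altogether, the real part of the spatial form of $\mathcal L_\theta$ is at least
$$C^{-1}\int\big(\mathcal E+(\nu g+\alpha\mathcal D)(\pi_\theta,\bar\pi_\theta)\big)-C\|v\|^2 .\tag{5.6}$$
In particular, the equation is parabolic and its propagator is bounded uniformly in $\lambda$. The $L^2H^1$ norm of a solution is at most a fixed power of $\lambda$ times the norm of the data. All this remains true when $\theta$ is decreased.

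*Step 4: weighted estimates.* For $\rho<r_0$, write $\xi=vY+y^j\partial_j$. With the notation of (3.2),
$$\mathcal E\gtrsim\theta\varphi\int_0^1\big(|Z'|^2+\langle KZ,Z\rangle\big)\,ds .$$
This integral controls $|y|^2$, because $y=Z'(s)-\int_0^sKZ$. By (3.2) it then controls $W|v|^2$. The Gauss lemma gives $-i\nabla_xv=\frac12c^2g(cx)y+c\,a(cx)v$, and $|a(cx)|^2\lesssim W$ up to a negligible error. Thus, with the same errors,
$$\mathcal E\gtrsim\theta\varphi\big(|y|^2+|\nabla v|^2+W|v|^2\big).$$

Test the equation against $\omega^2\bar v$, and apply (5.6) to $\omega v$. The additional terms are $O(|v\nabla\omega|^2)$, or are products of $v\nabla\omega$ with the quantities $y$ and $(\nu g+\alpha\mathcal D)\pi$ attached to $\omega v$ and $\pm\theta$. We absorb them by the Cauchy–Schwarz inequality, using $|y|\lesssim|\pi_\theta|+\lambda^{6n}|\omega v|$ when $\theta\varphi<\lambda^{-12n}$. This proves (5.3), with an extra term $C^{-1}\nu\|\pi_\theta\|^2$ on the left. It holds for the Dirichlet problem, and also on $X$ if $\omega$ is constant for $\rho\ge r_0$.

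Take $\omega=\exp(s\min(\rho,r_0))$, with $s=(\theta/T)^{1/2}/\log\lambda$. Then $\omega\lesssim1$ on the support of $\mathbf 1_0$, and
$$\int_0^T\frac{s^2\,dt}{\theta\varphi+\lambda^{-12n}}\lesssim1,\qquad sr_0\ge\frac{\sqrt w}{\log\lambda}.$$
So solutions with data supported there are $O(\lambda^{-\infty})$ in $L^\infty L^2\cap L^2H^1$ on $\rho\ge r_0/2$. We may therefore impose the Dirichlet condition at $r_0$, or insert finitely many bounded multipliers equal to $1$ on $\rho\le r_0$, at a cost $O(\lambda^{-\infty})$.

*Step 5: independence of $\theta$.* Formally, a solution of $\mathcal L_\theta v=0$ is $e^{-i\Phi^*}(\det B)^{1/2}$ times a solution of the original equation evaluated at $\mathfrak r$. Differentiating this substitution in $\theta$ defines a first order operator $\mathcal A_\theta$, with principal part $(\mathfrak r_\theta/\mathfrak r_\rho)\partial_\rho$. At $t=0$ and $t=T$ it is multiplication by $\varphi'f/2$.

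If the coefficients were holomorphic in $\mathfrak r$, the chain rule in polar coordinates would give $\partial_\theta\mathcal L_\theta=[\mathcal A_\theta,\mathcal L_\theta]$. In our case it gives
$$\partial_\theta\mathcal L_\theta=[\mathcal A_\theta,\mathcal L_\theta]+\mathcal R_\theta ,$$
where $\mathcal R_\theta$ collects the terms in which $\partial/\partial\bar{\mathfrak r}$ falls on a Taylor extension. For such an extension,
$$\partial_{\bar{\mathfrak r}}\,b(\mathfrak r)=\frac{(i\sigma)^m}{2\,m!}\,b^{(m+1)}(\rho).$$
The coefficient of $\partial_t$ in (5.4) is constant. So $\mathcal R_\theta$ is a bilinear form in $(v,\nabla v)$ and $(\tilde v,\nabla\tilde v)$. Its coefficients are negligible, by the bounds on $Z$ and, for the terms coming from $\nabla\psi$, by Lemma 3.1.

Let $v_\theta$ solve $\mathcal L_\theta v_\theta=0$, with data $e^{\theta\varphi'(0)f/2}v_0$. Here $v_0$ is smooth, normalized and supported in the ball of $\mathbf 1_0$. Then $\partial_\theta v_\theta-\mathcal A_\theta v_\theta$ has zero data and source $-\mathcal R_\theta v_\theta$. It is negligible by (5.6). Hence $\mathbf 1_Te^{-\theta\varphi'(T)f/2}v_\theta(T)$ is independent of $\theta$, up to a negligible error. Both exponential weights are bounded on the two balls. With Step 4, this proves ii).

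For i), deform each cutoff into the value at $\mathfrak r$ of its Taylor polynomial of some degree $m'$. The corresponding jump of $\partial_\theta v_\theta-\mathcal A_\theta v_\theta$ acquires an error $O(\theta^{m'})$, which is negligible for large $m'$. The deformed cutoffs are bounded and equal $1$ on $\rho\le r_0$, so Step 4 removes them. ∎

### 5.2. Strongly curved regions

Until the end of §6 we use the rescaled variables of §3.3, with $\tau_1=\tau$.

**Lemma 5.2.** *There is $c_0>0$, independent of $\eta$ and $\delta$, with the following property. If $\mathcal V$ is a word of duration $3$ and $\int_1^2\hat\kappa\ge\Lambda$, where $1\le\Lambda\le\lambda$, then*
$$\|\mathbf 1_{\rho\le2M^5}\,\mathcal V\,\mathbf 1_{\rho\le2M^5}\|\lesssim M^C\Lambda^{-c_0}.$$

*Proof.* We may assume that $\Lambda$ exceeds a large power of $M$. Cover the two sets by unit balls. It suffices to treat one pair of balls. Let $\gamma_1$ be the geodesic joining their centers. By convexity it stays within $O(M^5)$ of $\gamma$.

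Let $\psi$ be the square of a smooth function, supported in $[\frac12,\frac52]$ and equal to $1$ on $[1,2]$. By the second variation formula, the second derivative of $d(\gamma,\gamma_1)^2/2$ bounds the square of the relative velocity. Integrating against $\psi$ and using (3.4), we find $\int\psi\hat\kappa_1\gtrsim M^{-C}\Lambda$, where $\hat\kappa_1$ refers to $\gamma_1$.

We now work in the coordinates of $\gamma_1$. By (3.1) and (3.3), $\hat\kappa_1\lesssim1+\operatorname{avg}_{B(w)}\operatorname{tr}\mathsf k$. Integrate (3.7) against $\psi$, and absorb the errors using $|\psi'|\sqrt{\hat\kappa_1}\lesssim1+\psi\hat\kappa_1$. We get
$$\int_{1/2}^{5/2}\sup_{B(w)}W\,dt\ \ge\ \Lambda_1:=M^{-C}\Lambda .$$

Apply Proposition 5.1 with $\theta=\theta_0$ and rescaled radius $r_0=w$. Let $v$ be a normalized solution of the Dirichlet problem. By (5.3), there is a time $t_*\in[\frac12,\frac52]$ at which $\sup_{B(w)}W\ge1$ and
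$$\int P|v(t_*)|^2\lesssim\Lambda_1^{-1},\qquad P=W(t_*)\big/\sup_{B(w)}W(t_*).$$
On $B(3w)$, $P$ differs negligibly from a polynomial of degree $m$. Put
$$r_1=Cw\Lambda_1^{-1/(2m)},\qquad\omega(x)=r_1+\operatorname{dist}\big(x,\ B(w)\cap\{P\le\Lambda_1^{-1/2}\}\big).$$
Then $\|\omega v(t_*)\|\lesssim r_1$.

Any ball of radius $r\in[r_1,w]$ that meets $B(w)$ contains a ball of comparable radius on which $P\gtrsim(r/w)^m$. It therefore contains such a ball on which $\omega\gtrsim r$. This last property is clear for the other values of $r$. Poincaré's inequality gives $\|v\|^2\lesssim r^2\|\nabla v\|^2+r^{-2}\|\omega v\|^2$ for all $r>0$. Hence
$$\|v\|^2\lesssim\|\nabla v\|\,\|\omega v\| .$$

Let $\mu(t)=e^{-Ct}\|v(t)\|^2$ and $\mathcal Z(t)=r_1^2+\int_{t_*}^t\mu$. On $[t_*,t_*+\frac14]$, (5.3) gives $\|\omega v\|^2\lesssim\mathcal Z$, and then $\mu'\le-c_1\mu^2/\mathcal Z$ for a constant $c_1>0$. So $\mu\mathcal Z^{c_1}$ is nonincreasing. At the final time $\mathcal Z\ge\mu/4$, and thus $\mu^{1+c_1}\lesssim r_1^{2c_1}$. This proves the lemma. ∎

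## 6. Comparison with a convex potential on $\mathbb R^n$

### 6.1. The model

Let $P$ be a convex polynomial of degree at most $m+2$, with $P(0)=0$ and $\nabla P(0)=0$. Since $0\le P(sy)\le P(y)$ for $0\le s\le1$, all coefficients of $s\mapsto P(sy)$ are $O(P(y))$. Also $y\cdot\nabla P\ge P$. Consequently, for small $\vartheta>0$,
$$P(y\pm y')\lesssim P(y)+P(y'),\qquad\tfrac\vartheta2P(y)\le\operatorname{Im}P(e^{i\vartheta}y)\le C\vartheta P(y).\tag{6.1}$$

Put $d_P(y)=\frac{w^2}2\operatorname{avg}_{B(y,w)}\Delta P$. By equivalence of norms on polynomials,
$$d_P(y)\approx\sup_{|y'|\le w}\big(P(y+y')-P(y)-y'\cdot\nabla P(y)\big).$$
Apply (6.1) at the origin, and also at $y$ after subtracting the tangent plane there. This gives $d_P(y)+P(y)\approx d_P(0)+P(y)$. The coefficients of $s\mapsto d_P(sy)$ are therefore $O(d_P(y)+P(y))$, and
$$\operatorname{Re}d_P(e^{i\vartheta}y)\ge-C\vartheta^2P(y),\qquad|d_P(e^{i\vartheta}y)|\lesssim w^{m+2}\sup_{B(1)}P+P(y).\tag{6.2}$$
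We fix a sufficiently small $\vartheta$, depending only on $m$ and $n$.

**Lemma 6.1.** *Let $\mathcal S$ be a finite product of free steps $\exp(i\varsigma e^{-2i\vartheta}\Delta)$, of total duration between $\frac12$ and $2$, and of multiplications by $\exp(iP_j(e^{i\vartheta}y))$, with $P_j$ as above. Let $\mathcal S'$ be obtained by multiplying some of the latter factors by $\exp(-d_{P_j}(e^{i\vartheta}y))$. Then*
$$\|\mathcal S+\zeta(\mathcal S'-\mathcal S)\|\le1\qquad\text{for all complex }\ |\zeta|\le\zeta_0:=C^{-1}w^{-m-2}.$$

*Proof.* Regard each multiplication as the flow of an ordinary differential equation during an auxiliary unit time. For a unit vector $u_0$, let $u$ be its evolution under $\mathcal S$. Let $\mathfrak d$ be the integral of $\|\nabla u\|^2$ over the free steps, plus that of $\langle P_ju,u\rangle$ over the others. By (6.1), $\mathfrak d\lesssim1-\|\mathcal Su_0\|^2$. By (6.2), the same holds for $\mathcal S'$.

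Put $n_j=\sup_{B(1)}P_j$ and $\mathcal N=\sum n_j$. We first show that
$$1-\|\mathcal S\|^2\gtrsim\min(1,\mathcal N).\tag{6.3}$$
At some instant, in some step $j$, we have $\langle P_ju,u\rangle\le n_j\mathfrak d/\mathcal N$ and $n_j>0$. Let $\omega=\min(1,P_j/n_j)$. By (6.1), $\omega$ is uniformly Lipschitz, and its supremum on every unit ball is $\gtrsim1$. So $\|u\|^2\lesssim\|\nabla u\|^2+\|\omega u\|^2$.

The total variation of $\|\omega u\|^2$ is $O(\mathfrak d+\mathfrak d^{1/2}\sup\|\omega u\|)$. Hence $\sup\|\omega u\|^2\lesssim\mathfrak d(1+1/\mathcal N)$. Integrating over the free steps gives $\|\mathcal Su_0\|^2\lesssim\mathfrak d(1+1/\mathcal N)$, which proves (6.3).

For unit vectors $u_0,u_1$, put $a=\langle\mathcal Su_0,u_1\rangle$, $a'=\langle\mathcal S'u_0,u_1\rangle$ and $b=1-|a|$. Then
$$1-\|\mathcal S^*u_1\|^2\le2b,\qquad1-\|\mathcal S'u_0\|^2\le2(b+|a'-a|).$$
Duhamel's formula, (6.2) and the trivial bound $|a'-a|\le2$ give
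$$|a'-a|\lesssim w^{m+2}\min(1,\mathcal N)+\big(b\,(b+|a'-a|)\big)^{1/2}.$$
By (6.3), $|a'-a|\lesssim w^{m+2}b$. Thus $|a+\zeta(a'-a)|\le1$ for $|\zeta|\le\zeta_0$. ∎

### 6.2. Proof of Proposition 2.3

We may assume $l\ge6$. We shall construct an operator-valued polynomial $\mathcal P$, of degree at most $M$, such that
$$\|\chi_lG(\zeta)^l\chi_0-\mathcal P(\zeta)\|\lesssim M^{-2\ell}\ \ (0\le\zeta\le1),\qquad\|\mathcal P(\zeta)\|\le\lambda\ \ (|\zeta|\le\zeta_0).\tag{6.4}$$
We use Proposition 5.1 with $\theta=M^{-5}$ and rescaled radius $r_0=M^5$. Choose $\Lambda=M^{C_1}$ so that the bound of Lemma 5.2 is $O(M^{-2\ell})$.

Suppose that $\int_j^{j+1}\hat\kappa\ge\Lambda$ for some $1\le j\le l-2$. By Proposition 5.1 i) we may insert cutoffs at times $j-1$ and $j+2$. Lemma 5.2 then gives (6.4) with $\mathcal P=0$. So assume from now on that $\int_1^{l-1}\hat\kappa\le M\Lambda$.

*Step 1: removing the small terms.* Let $\varsigma\approx M^{-C_2}$, with $C_2$ large. Choose a grid $t_0<\dots<t_L$ of step $\varsigma$, with $|t_0-2|\le\frac1{10}$ and $t_L=l-t_0$. By averaging in $t_0$, we can arrange that the integral of $\hat\kappa$ within distance $2\varsigma$ of the two ends is $O(\varsigma M\Lambda)$.

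Fix a word occurring in $G(\zeta)^l$, and apply Proposition 5.1 ii). We modify only the part of $\mathcal V^\theta$ between $t_0$ and $t_L$. There $\theta\varphi\gtrsim M^{-6}$, so normalized solutions are $O(M^3)$ in $L^2H^1$. The constant $d_*$ contributes only a scalar factor at most $1$, which we leave implicit.

By Duhamel's formula we may delete the terms $E_j$ of (3.6), at a cost $O(h^{3/4}M^C)$. We are left with
$$\partial_tv=ic^{-2}\Delta v-\tfrac i4c\ddot c|x|^2v+i\mathsf Vv,\qquad\mathsf V=(W+i\alpha d)(t,cx).\tag{6.5}$$
This equation and its transpose obey the same energy bounds. Indeed the quadratic term is dissipative, and $\operatorname{Im}\mathsf V\ge-O(\tau)$ by (3.5) and Step 2 of §5.1.

*Step 2: averaging in time.* Let $\psi_j\ge0$, $0<j<L$, be smooth bumps at scale $\varsigma$, supported in $[t_{j-1},t_{j+1}]$, with sum $1$ on $[t_1,t_{L-1}]$. Put $\mathsf V_j=\int\psi_j\mathsf V\,dt$. We replace $\mathsf V$ by $\sum\mathsf V_j\delta_{t_j}$, that is, by multiplication by $e^{i\mathsf V_j}$ at time $t_j$.

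To estimate the error, interpolate linearly between the two potentials. The derivative of a matrix element along this path is $i\iint(\partial_t\mathcal B)\,v\tilde v$. Here $\mathcal B$ is the primitive of the difference of the potentials, with $\mathcal B(t_0)=0$, and $v,\tilde v$ solve the interpolated equation and its transpose. The potentials cancel in the identity
$$\partial_t(v\tilde v)=ic^{-2}\operatorname{div}(\tilde v\nabla v-v\nabla\tilde v).$$
After integration by parts, the error is therefore at most a constant times
$$\|\mathcal B(t_L)\|_\infty+M^3\|\nabla\mathcal B\|_{L^2L^\infty}\lesssim M^C\varsigma^{1/2}.$$
We used that $\mathcal B(t)$ and its gradient are bounded by $M^C\big(\varsigma+\int_{|s-t|\le\varsigma}\hat\kappa\big)$. The exponent $C$ does not depend on $C_2$.

*Step 3: convexity.* Let $W_j$ be the Taylor polynomial of degree $m$ of $\int\psi_jW\,dt$, plus
$$h^{1/2}\big((1+|x|^2)^{m/2+1}-1\big).$$
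By (3.7), the Hessian of the first part is half the Taylor polynomial of $\int\psi_j\mathsf k\,dt$, up to $O(h^{3/4}M^C\langle x\rangle^m)$. For $|x|\le h^{-1/2}$, this Taylor polynomial is nonnegative up to a negligible error, because $\mathsf k\ge0$. For larger $x$ it is $O(M^C|x|^{m-2})=O(hM^C|x|^m)$. The Hessian of the added term is at least $h^{1/2}\langle x\rangle^m$. So $W_j$ is convex on all of $\mathbb R^n$.

Replace $\mathsf V_j$ by $(W_j+i\alpha(t_j)d_{W_j})(c(t_j)x)$. By (3.7), the errors on $|x|\le r_0$ add up to at most
$$M^C\Big(\varsigma+\int_{\mathcal J}\hat\kappa\Big)+h^{1/4},$$
where $\mathcal J$ is the $\varsigma$-neighborhood of the jumps of $\alpha$ in $[t_0,t_L]$, and $C$ is again independent of $C_2$. Because of the average in the definition of $F$, the mean of $\int_{\mathcal J}\hat\kappa$ over the words is $O(\varsigma M\Lambda)$. We now fix $C_2$ so that the errors of Steps 2 and 3 are $O(M^{-2\ell})$ on average.

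By (6.1) and (6.2), the new multipliers have modulus at most $1$ on $\mathbb R^n$. By Proposition 5.1 ii), we may restrict the data at time $t_0$ to $|x|\le r_0/2$. An exponential weight of slope $M^{-4}$ then shows that removing the Dirichlet boundary costs $O(\lambda^{-\infty})$.

Let $\mathcal P(\zeta)$ be the average over the words of the operator obtained by all these modifications. It is a polynomial of degree at most $l$, and it satisfies the first part of (6.4).

*Step 4: complex $\zeta$.* The choices in different unit time intervals are independent. The factors of $\mathcal P$ before $t_0$ and after $t_L$ are quadratic in $\zeta$, with bounded coefficients. By (5.2), the kernel of the middle factor is a bounded function times
$$\mathcal K_\zeta(cx,cx'),\qquad c=c(t_0)=c(t_L),\qquad|x|,|x'|\le r_0 ,$$
where
$$\mathcal K_\zeta(x_L,x_0)=(4\pi i\varsigma)^{-nL/2}\int e^{i\mathcal I}\prod_{b=2}^{l-3}\Big(1-\zeta+\zeta\operatorname*{avg}_{\frac18\le s\le\frac14}\ \prod_{b+s\le t_j\le b+1-s}e^{-d_{W_j}(x_j)}\Big)\,dx_1\cdots dx_{L-1},$$
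$$\mathcal I=\sum_{j=0}^{L-1}\frac{(x_{j+1}-x_j)^2}{4\varsigma}+\sum_{j=1}^{L-1}W_j(x_j).$$
The contour is $x_j\in c(t_j)\mathbb R^n$. The leading term $h^{1/2}(x^2)^{m/2+1}$ of $W_j$ makes the integral converge absolutely. By Cauchy's theorem we may translate each contour, and rotate it to any angle in $(0,\vartheta]$.

Write $c=s_1+s_2e^{i\vartheta}$, with $s_1,s_2\ge0$. Let $(x_j^*)$ minimize the convex function $\mathcal I$ among real paths with endpoints $s_1(x,x')$. Move the contour to $x_j=x_j^*+e^{i\vartheta}y_j$, so that the endpoints of $y$ are $s_2(x,x')$.

In the expansion of $\mathcal I$ at $x^*$, the constant term is real and the linear terms at interior points vanish. Let $\mathcal I_*$ be the minimum of $\mathcal I$ as a function of the endpoints. The remaining linear term is
$$s_2e^{i\vartheta}\,(x,x')\cdot\nabla\mathcal I_*(s_1x,s_1x').$$
Its imaginary part is nonnegative, since $\mathcal I_*$ is convex and minimal at $0$.

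What remains is the kernel of a product of averages of the operators in Lemma 6.1, with
$$P_j(y)=W_j(x_j^*+y)-W_j(x_j^*)-y\cdot\nabla W_j(x_j^*),$$
preceded and followed by one free step. These two free steps have norm $O(\varsigma^{-n/4})$, from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$ respectively. Hence $|\mathcal K_\zeta(cx,cx')|\lesssim\varsigma^{-n/2}$ for $|\zeta|\le\zeta_0$. So $\|\mathcal P(\zeta)\|\le M^C\le\lambda$, and (6.4) is proved.

*Step 5: end of the proof.* Markov's inequality states that a polynomial of degree $J$, bounded by $1$ on an interval of length $s$, has derivative at most $2J^2/s$ there. We apply it to matrix elements.

By (6.4), the $\ell$-th derivative of $\chi_lG^l\chi_0-\mathcal P$ is $O(1)$ on $[0,1]$. Also $\mathcal P=O(1)$ on $[0,1]$, since $G$ is a contraction there.

By Cauchy's estimates, on $[0,\zeta_0/2]$ we may replace $\mathcal P$ by its Taylor polynomial of degree $C\log\lambda$. This changes $\mathcal P$ and its first $\ell$ derivatives by $O(1)$. Markov's inequality now gives
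$$\|\mathcal P^{(\ell)}(\zeta)\|\lesssim\big(\zeta_0^{-1}\log^2\lambda\big)^\ell,\qquad0\le\zeta\le\zeta_0/2 .$$
For small $\delta$ we have $\zeta_0^{-1}\log^2\lambda\le M^\varepsilon$. This proves Proposition 2.3, and completes the proof of Theorem 1. ∎

## 7. Failure of the estimates without loss

We prove Theorem 2. The mechanism is that a wave travelling along a thin flat strip is almost totally reflected by the negative curvature on both sides.

*Step 1: one strip.* Let $j\ge4$ and $0<b<\frac14$. Consider on $\mathbb R^2$ the metric $dx^2+H(x)^2ds^2$, with $H$ even and
$$H^{-2}=1-c_j(|x|-b)_+^j\qquad\text{for }|x|\le1 .$$
The curvature is $-H''/H\le0$. We continue $H$ by interpolating $H''/H$, with a fixed cutoff, to the value $1$ for $|x|\ge2$. If $c_j$ is small, the derivatives of the curvature of each order $k\le j-3$ are bounded independently of $j$ and $b$. Call this surface $\Sigma_j$.

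For large $\lambda$, set
$$r=(c_j\lambda^2)^{-1/(j+2)},\qquad b=r^{1/2},\qquad L=r^{3/8}.$$
Conjugate $-\Delta$ by $\sqrt H$ and take the Fourier mode $e^{i\mu s}$, where $\mu=\lambda+O(1/L)$. We obtain $\mu^2+\mathsf P$ plus a bounded potential, with
$$\mathsf P=-\partial_x^2+\mu^2(H^{-2}-1).$$
The bounded potential has an effect $o(1)$ for $t\le L^2$.

The potential of $\mathsf P$ is repulsive, with slope $\gtrsim\lambda^2$ on $\frac12\le|x|\le1$. The Morawetz identity with multiplier $\tanh x\,\partial_x$ therefore gives
$$\int_0^1\int_{\frac12\le|x|\le1}|e^{-it\mathsf P}y|^2\lesssim\lambda^{-1}\qquad\text{if }\ \|y\|+\lambda^{-1}\|y'\|\lesssim1 .\tag{7.1}$$

*Step 2: a long-lived state.* Let $\mathcal Y''+x^j\mathcal Y=0$, with $\mathcal Y(0)=0$ and $\mathcal Y'(0)=1$. The asymptotics of Bessel functions give $|\mathcal Y|\lesssim\langle x\rangle^{-j/4}$ and $|\mathcal Y'|\lesssim\langle x\rangle^{j/4}$ for $x\ge0$.

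Let $y_0=b^{-1/2}\cos(\pi x/2b)\mathbf 1_{|x|\le b}$ and $r_\mu=(c_j\mu^2)^{-1/(j+2)}$. Define the $C^1$ function
$$y=y_0-\tfrac\pi2b^{-3/2}r_\mu\,\chi(2x)\,\mathcal Y\big((|x|-b)_+/r_\mu\big).$$
Then $\|y-y_0\|\lesssim r^{3/4}$ and $\|y'\|\lesssim\lambda$. With $E=(\pi/2b)^2$, we have $(\mathsf P-E)y=e_1+e_2$, where
$$\|e_1\|\lesssim r^{-1/4},\qquad\|e_2\|\lesssim r^{-(j+3)/4},\qquad\operatorname{supp}e_2\subset\{\tfrac12\le|x|\le1\}.$$
By (7.1), for $t\le L^2$ the quantity $\langle e^{-it(\mathsf P-E)}y,y\rangle$ varies by at most
$$CL^2r^{-1/4}+CL\lambda^{-1/2}r^{-(j+3)/4}\lesssim r^{1/8}.$$
Thus $e^{-it\mathsf P}y_0=e^{-itE}y_0+o(1)$ in $L^2$, uniformly in $\mu$ and in $t\le L^2$.

On $\Sigma_j\times\mathbb R^{n-2}$, take the data
$$y_0(x)\,e^{i\lambda s}L^{-(n-1)/2}A(s/L,x''/L),\qquad\hat A\in C_0^\infty,\quad\|A\|_2=1 .$$
For each $t\le L^2$, at least half of the mass of the solution lies in a set of volume $O(bL^{n-1})$. By Hölder's inequality, its $L^pL^q$ norm is at least a constant times
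$$L^{2/p}(bL^{n-1})^{\frac1q-\frac12}=(L/b)^{\frac12-\frac1q}\approx\lambda^{(\frac12-\frac1q)/(4j+8)}.\tag{7.2}$$

*Step 3: gluing.* The lower bound (7.2) is stable under perturbations of the solution that are small in $L^\infty L^2$. Once $\lambda$ is fixed, we may therefore mollify $H''/H$ at a very small scale. This makes $\Sigma_j$ smooth and keeps the bounds of order at most $j-3$.

By Duhamel's formula with a slowly varying cutoff, (7.2) also persists when $\Sigma_j$ is replaced by a complete surface containing a sufficiently large ball of $\Sigma_j$. Outside this ball, $\Sigma_j$ contains two disjoint hyperbolic half-planes.

Take a sequence of such surfaces, remove these half-planes, and glue the pieces in a chain along the boundary geodesics, keeping one half-plane in the first piece. The result is a smooth Cartan–Hadamard surface $\Sigma$. Put $X=\Sigma\times\mathbb R^{n-2}$.

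For i), use one piece for each $j$, with $\lambda=\lambda_j$ so large that $\mathcal C_X(\lambda_j)\ge j\,\omega(\lambda_j)$. A given derivative of the curvature is bounded on each piece, and uniformly on all but finitely many. So $X$ has bounded geometry.

For ii), keep $j=k+4$ fixed and let $\lambda$ tend to infinity along the chain. ∎
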